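\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\SH}{\operatorname{SH}}
\newcommand{\CH}{\operatorname{CH}}

\begin{document}

\title{Pinched Contact Forms and the Second Closed Reeb Orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of a second closed Reeb orbit on explicit $C^0$-open sets of contact forms in all dimensions, with no hypothesis on the indices, periods or degeneracy of the orbits. We first show that an iterated orbit can have local homology in an extreme degree only if the underlying simple orbit is homologically visible. It follows that a star-shaped hypersurface in $\R^{2n}$ lying between two spheres with $R^2/r^2<(2n+1)/(2n-1)$ has two closed characteristics. Similar results hold near other periodic Reeb flows, and in particular for Finsler metrics $C^0$-close to the round one. In $\R^6$, we obtain two closed characteristics on the boundary of every star-shaped domain within a factor of $\sqrt2$ of a convex body.
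\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the second closed orbit of a Reeb flow in dimensions above three. We show that it exists for every contact form in certain $C^0$-open sets. The closed orbits are allowed to be degenerate, arbitrarily short and of any index.

A Reeb flow on the standard contact $S^{2n-1}$ is conjectured to have at least $n$ simple closed orbits. This is known for $n=2$ \cite{CGH,GHHM}, and Ginzburg and G\"oren \cite{GGo} gave a short proof, intended as a step towards higher dimensions. For $n\geq 3$, the conjecture holds for dynamically convex flows \cite{CGG1}, and non-degenerate flows have two closed orbits \cite{AGKM}. In general, as is stressed in \cite{CGG2}, even a second orbit is not known to exist.

The difficulty is already present near the round sphere. Ekeland and Lasry \cite{EL} found $n$ closed characteristics on every \emph{convex} hypersurface lying between spheres of radii $r$ and $R<\sqrt2\,r$. Their theorem has been extended to star-shaped hypersurfaces and to other contact manifolds; see \cite{AGH,BLMR,Gu,Ke}. These extensions retain a hypothesis which excludes or controls short orbits. Indeed, a $C^0$-small perturbation can create arbitrarily short orbits, and the orbits detected by the variational argument might all be iterates of one of them.

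Here we dispense with all such hypotheses, at the price of obtaining only two orbits. The results are as follows.
\begin{itemize}
\item A star-shaped hypersurface in $\R^{2n}$ lying between spheres with $R^2/r^2<(2n+1)/(2n-1)$ has two closed characteristics (Corollary \ref{cor:sphere}).
\item A Finsler metric on $S^n$ whose norm lies between the round one and $(2n-1)/(2n-3)$ times the round one has two closed geodesics. There is no curvature condition (Corollary \ref{cor:finsler}).
\item Both statements are cases of Theorem \ref{thm:main}, which applies near periodic Reeb flows and also bounds the two periods. It yields such a neighborhood of every ellipsoid and every Katok metric (Corollary \ref{cor:torus}).
\item On $S^5$, every contact form within a factor of two of an arbitrary dynamically convex form has two closed orbits (Theorem \ref{thm:S5}).
\end{itemize}

The proofs rest on an alternative for a hypothetical unique simple orbit $x$. If $x$ has non-zero local homology, it cannot be short: it would have to cancel against an orbit of comparable period, while the next available orbit is twice as long. If the local homology of $x$ vanishes, its iterates may still be visible. However, they never reach the two extreme degrees allowed by the mean index (Theorem \ref{thm:local}), and a periodic flow has homology in exactly these degrees.

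Two comments are in order. First, these results fall short of the conjecture. We find two orbits rather than $n$, and the existence of a second orbit for an arbitrary contact form on $S^{2n-1}$ remains open. What is new, as far as we know, is that the conclusion holds on $C^0$-neighborhoods of the model flows with no condition on the orbits.

Second, several ingredients come from earlier work. The comparison of action windows for nested domains is used in \cite{AGH,Gu,Ke}. That local homology in an extreme degree forces an extremum of a generating function is known; see \cite{GG1} and, for a recent application, \cite{CGG2}. We combine this with the cyclic symmetry of an iterated orbit, in the manner of Gromoll and Meyer. The last step in Section \ref{sec:S5}, where a unique orbit is shown to be a symplectically degenerate maximum, follows \cite{GG2,GGo,GHHM}.

Sections \ref{sec:local} and \ref{sec:pinched} use only Hamiltonian Floer theory on Liouville domains. Section \ref{sec:S5} also quotes the theorem of \cite{GHHM} on symplectically degenerate maxima, whose proof is written in terms of contact homology.

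\section{Iterated local homology}
\label{sec:local}

All maps and contact forms are smooth, and all homology groups have rational coefficients.

\subsection{Iterations of a germ}
Let $F$ be the germ of a Hamiltonian diffeomorphism at a fixed point $0\in\R^{2m}$, $m\geq1$, together with an isotopy to the identity fixing $0$. Write $\Delta(F)$ for the mean index and $\mu_\pm(F)$ for the upper and lower semicontinuous extensions of the Conley--Zehnder index. Then $\Delta(F^k)=k\Delta(F)$ and
\begin{equation}
\label{eq:index}
\Delta(F)-m\leq\mu_-(F)\leq\mu_+(F)\leq\Delta(F)+m;
\end{equation}
see \cite{Lo}. When $0$ is an isolated fixed point, the local Floer homology $\HF_*(F)$ is defined and is supported in $[\mu_-(F),\mu_+(F)]$; see \cite{GG1}.

We recall its finite-dimensional description. Write $F$ as a composition of $N$ germs that are $C^1$-close to the identity, with generating functions $g_1,\dots,g_N$. Extend this sequence periodically and consider the discrete action
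$$
A_k(u,v)=\sum_{i\in\Z/kN\Z}\big(\langle v_i,u_i-u_{i+1}\rangle+g_i(u_{i+1},v_i)\big)
$$
near the origin of $E=(\R^{2m})^{kN}$. Its critical points correspond to the fixed points of $F^k$. With the overall sign of $A_k$ chosen to match the grading conventions, the following holds.
\begin{itemize}
\item[(DA)] The Morse index of $A_k$ at $0$ is $\mu_-(F^k)+mkN$, and the nullity is $\mu_+(F^k)-\mu_-(F^k)$. If $0$ is an isolated fixed point of $F^k$, the critical groups satisfy $C_{j+mkN}(A_k)\cong\HF_j(F^k)$.
\end{itemize}
See \cite{HHM,Ma} for the discrete action. The comparison with Floer homology reduces, by the splitting argument of \cite{GG1}, to the standard cases of non-degenerate and of unipotent germs.

\begin{Theorem}
\label{thm:local}
Assume that $0$ is an isolated fixed point of $F^k$, and that $\HF_j(F^k)\neq0$ for some $j$ with
$$
|j-k\Delta(F)|>m-1.
$$
Then $\HF_*(F^k)$ and $\HF_*(F)$ are both one-dimensional.
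\end{Theorem}

\begin{proof}
Suppose first that $j>k\Delta(F)+m-1$. By \eqref{eq:index}, $j>\mu_+(F^k)-1$. Hence $j=\mu_+(F^k)$.

The group $G=\Z/k\Z$ acts orthogonally on $E$ by shifting the index $i$ by $N$, and it preserves $A_k$. The fixed subspace $E^G$ is identified with $(\R^{2m})^N$, and the restriction of $A_k$ to it is $kA_1$.

Let $K$ be the kernel of the Hessian of $A_k$ at $0$, and set $\nu=\dim K$. For small $w\in K$, there is a unique small $h(w)\in K^\perp$ such that $\nabla A_k(w+h(w))\in K$. Set
$$
f_k(w)=A_k(w+h(w)).
$$
The origin is an isolated critical point of $f_k$. By (DA) and the shifting theorem of Gromoll and Meyer \cite{Ch,GM},
\begin{equation}
\label{eq:shift}
\HF_*(F^k)\cong C_{*-\mu_-(F^k)}(f_k).
\end{equation}
In particular, $C_\nu(f_k)\neq0$.

An isolated critical point of a function on $\R^\nu$ has $C_\nu\neq0$ if and only if it is a strict local maximum. Likewise, it has $C_0\neq0$ if and only if it is a strict local minimum. In either case, the critical groups have total dimension one; see \cite{Ch}. (These statements are trivially true when $\nu=0$.) Thus $f_k$ has a strict local maximum at $0$, and $\dim\HF_*(F^k)=1$.

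We now restrict to the fixed subspace. The Hessian commutes with $G$, so the kernel of the Hessian of $A_k|_{E^G}$ is $K^G=K\cap E^G$. By uniqueness, $h$ is equivariant, and hence $h(w)\in E^G$ for $w\in K^G$. At points of $E^G$, the gradient of $A_k$ lies in $E^G$ and is the gradient of $A_k|_{E^G}$. It follows that $h|_{K^G}$ is the map given by the same reduction applied to $kA_1$. Therefore
$$
f_k|_{K^G}=kf_1.
$$
A strict local maximum remains one after restriction to a subspace. So $f_1$ has a strict local maximum at $0$, and \eqref{eq:shift} for $k=1$ gives $\dim\HF_*(F)=1$.

If $j<k\Delta(F)-m+1$, then $j=\mu_-(F^k)$, and the same argument applies with minima in place of maxima.
\end{proof}

\begin{Example}
The restriction to extreme degrees is essential in this argument. The function $t^3-t|z|^2$ on $\R\times\mathbb C$ is invariant under rotations of $z$ and has an isolated critical point at the origin. Its critical groups are non-zero in degrees $1$ and $2$, while those of its restriction $t^3$ to the fixed line vanish.
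\end{Example}

\subsection{Iterations of a closed orbit}
Let $y$ be an isolated closed Reeb orbit on a contact manifold of dimension $2m+1$. Its local symplectic homology $\SH_*(y)$ is the local Floer homology of the corresponding circle of one-periodic orbits of a Hamiltonian on the symplectization; see \cite{CGG1,Fe,GG2,McL}. It is graded so that a good non-degenerate orbit of index $\mu$ contributes in degrees $\mu$ and $\mu+1$. We call $y$ \emph{visible} if $\SH_*(y)\neq0$.

Let $x$ be a simple closed orbit with Poincar\'e return map $F$, and write $\Delta(x)=\Delta(F)$. The next lemma is known; cf.\ \cite{HM,McL}.

\begin{Lemma}
\label{lemma:cover}
If $x^k$ is isolated, then $\SH_j(x^k)$ is isomorphic to a direct summand of $\HF_j(F^k)\oplus\HF_{j-1}(F^k)$. For $k=1$, it is the whole space.
\end{Lemma}

\begin{proof}
The case $k=1$ is proved in \cite{Fe}. In general, pass to the $k$-fold cover of a tubular neighborhood of $x$. There $x^k$ lifts to a simple orbit $\tilde x$ with return map $F^k$.

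Lift the perturbed Hamiltonian and the almost complex structure used to compute $\SH_*(x^k)$. Every generator and every Floer cylinder has exactly $k$ lifts, and the lifted complex computes $\SH_*(\tilde x)$. The sum over lifts and the projection are chain maps, and their composition is multiplication by $k$. Thus $\SH_*(x^k)$ is a summand of $\SH_*(\tilde x)$, to which the first case applies.
\end{proof}

\begin{Corollary}
\label{cor:local}
Assume that $x^k$ is isolated.
\begin{itemize}
\item[(i)] If $x$ is not visible, then $\SH_*(x^k)$ is supported in
$$
[k\Delta(x)-m+1,\;k\Delta(x)+m].
$$
\item[(ii)] The groups $\SH_j(x^k)$ and $\SH_{j+2m+1}(x^k)$ cannot both be non-zero.
\end{itemize}
\end{Corollary}

\begin{proof}
In case (i), $\HF_*(F)=0$ by Lemma \ref{lemma:cover}. By Theorem \ref{thm:local}, $\HF_*(F^k)$ is then supported in $[k\Delta(x)-m+1,\,k\Delta(x)+m-1]$. Applying the lemma again gives (i).

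If both groups in (ii) were non-zero, $\HF_*(F^k)$ would be non-zero in two degrees at least $2m$ apart. By \eqref{eq:index}, these degrees would be $k\Delta(x)\pm m$. This contradicts Theorem \ref{thm:local}, according to which $\HF_*(F^k)$ is then one-dimensional.
\end{proof}

\section{Pinched contact forms}
\label{sec:pinched}

\subsection{Notation and conventions}
Let $(M^{2n-1},\xi)$, $n\geq2$, be a closed simply connected contact manifold which bounds a Liouville domain $W$ with $c_1(TW)=0$. Set $m=n-1$. Indices of closed orbits are computed using capping disks in $M$.

All contact forms define the cooriented contact structure $\xi$. We write $\alpha\leq\alpha'$ when $\alpha'/\alpha\geq1$ everywhere, and $\alpha<\alpha'$ when this inequality is strict everywhere. Closed orbits differing by a time shift are identified.

\subsection{The main theorem}
Let $\alpha_0$ be a contact form whose time-$T$ Reeb flow is the identity. Denote by $a_0\leq T$ the least period of a closed orbit of $\alpha_0$. Denote by $d$ the mean index of its orbits of period $T$. This is an even integer independent of the orbit, since the linearized flow over the time $T$ is a loop.

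\begin{Theorem}
\label{thm:main}
Let $\rho>1$ satisfy
\begin{equation}
\label{eq:rho}
\rho\leq1+\frac{a_0}{T}
\qquad\text{and}\qquad
\rho\,(|d|-1)\leq|d|+1.
\end{equation}
Then the Reeb flow of every contact form $\alpha$ with $\alpha_0\leq\alpha<\rho\alpha_0$ has at least two simple closed orbits of period less than $\rho T$.
\end{Theorem}

The proof is given in Section \ref{sec:proof}.

\subsection{Examples}

\begin{Corollary}
\label{cor:sphere}
Let $\Sigma\subset\R^{2n}$, $n\geq2$, be a smooth star-shaped hypersurface contained in $\{r\leq|z|<R\}$, where
$$
\frac{R^2}{r^2}\leq\frac{2n+1}{2n-1}.
$$
Then $\Sigma$ carries at least two simple closed characteristics of action less than $\pi R^2$.
\end{Corollary}

\begin{proof}
Let $\alpha_0$ be the standard form on the sphere of radius $r$. Then $a_0=T=\pi r^2$ and $d=2n$. Under the radial projection, the standard form on $\Sigma$ becomes a form $\alpha$ with $\alpha_0\leq\alpha<(R^2/r^2)\alpha_0$.
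\end{proof}

\begin{Corollary}
\label{cor:finsler}
Let $\Phi_0$ be the norm of the round metric on the unit sphere $S^n$, $n\geq3$. Let $\Phi$ be a Finsler metric such that, on non-zero vectors,
$$
\Phi_0\leq\Phi<\frac{2n-1}{2n-3}\,\Phi_0.
$$
Then $\Phi$ has at least two prime closed geodesics of length less than $2\pi(2n-1)/(2n-3)$.
\end{Corollary}

\begin{proof}
The unit cotangent bundle of $S^n$ is simply connected, and $c_1(T^*S^n)=0$. For the round metric, $a_0=T=2\pi$ and $d=2(n-1)$. The inequalities between the norms give the same inequalities between the contact forms on the unit cotangent bundles.
\end{proof}

Closed geodesics are oriented here, so the corollary is of interest for non-reversible metrics. Two closed geodesics for arbitrary Finsler metrics on $S^n$ are obtained in \cite{BL,DL,LD} for $n\leq4$. For the case of curvature pinching, see \cite{Ra}.

The same proof applies to the complex, quaternionic and Cayley projective spaces of real dimension $n\geq4$. There $d$ equals $n$, $n+2$ and $22$, respectively.

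\begin{Corollary}
\label{cor:torus}
Assume that the closure of the Reeb flow of a contact form $\beta$ on $M$ is a compact torus acting smoothly on $M$. Then every contact form sufficiently $C^0$-close to $\beta$ has at least two simple closed Reeb orbits.
\end{Corollary}

This covers all ellipsoids, the Katok metrics on $S^n$ for $n\geq3$, and the weighted flows on simply connected Brieskorn manifolds.

\begin{proof}
The torus preserves $\beta$. We identify the elements of its Lie algebra with vector fields, and denote by $X$ the Reeb field of $\beta$. For every small $\eta>0$, there are $T\geq1$ and an element $Y$ of the integer lattice with $|TX-Y|<\eta$. The form
$$
\alpha_0=\beta/\beta(Y/T)
$$
has Reeb field $Y/T$. Hence its time-$T$ flow is the identity.

The fields $Y/T$ lie in a small $C^1$-neighborhood of $X$. Therefore $a_0\geq c$ and $|d|\leq CT$, where the positive constants $c$ and $C$ do not depend on $\eta$. Thus \eqref{eq:rho} holds for $\rho=1+c'/T$, with $c'>0$ also independent of $\eta$. On the other hand,
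$$
\frac{\max(\beta/\alpha_0)}{\min(\beta/\alpha_0)}\leq1+\frac{C'\eta}{T}
$$
for a constant $C'$ independent of $\eta$.

Fix $\eta$ with $C'\eta<c'$. Every form $\alpha$ sufficiently $C^0$-close to $\beta$ then satisfies $\alpha_0\leq\alpha<\rho\alpha_0$ after multiplication by a constant, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Preliminaries and the proof}
\label{sec:proof}
A contact form $\alpha$ determines a Liouville domain in the completion of $W$. For an interval $I=(a,b)$ with $0<a<b$, denote by $\SH^I_*(\alpha)$ its symplectic homology in the action window $I$. The endpoints of all windows are chosen outside the action spectra involved, which are closed and nowhere dense.

We use the following standard properties; see \cite{CGG1,CO,Gu,Vi} for (SH1)--(SH3) and \cite{KvK} for (SH4).
\begin{itemize}
\item[(SH1)] The group $\SH^I_*(\alpha)$ vanishes when no closed orbit has period in $I$. If there are finitely many such orbits $y$, then
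$$
\dim\SH^I_j(\alpha)\leq\sum_y\dim\SH_j(y).
$$
If exactly one of them is visible, then $\SH^I_*(\alpha)$ is its local homology.

\item[(SH2)] For $\lambda>1$, there is a natural map $\SH^{(a,b)}_*(\alpha)\to\SH_*^{(\lambda a,\lambda b)}(\alpha)$. It is an isomorphism when $\SH_*^{(a,\lambda a)}(\alpha)$ and $\SH_*^{(b,\lambda b)}(\alpha)$ vanish.

\item[(SH3)] For $\alpha\geq\alpha'$, there are functorial maps $\SH^I_*(\alpha)\to\SH^I_*(\alpha')$. Rescaling identifies $\SH^I_*(\alpha/\lambda)$ with $\SH_*^{\lambda I}(\alpha)$. Under this identification, the map for $\alpha\geq\alpha/\lambda$ is the map in (SH2).

\item[(SH4)] Let $\alpha_0$ be as in Theorem \ref{thm:main}, and let $T$ be its only period in $I$. Then the Morse--Bott calculation gives
$$
\SH^I_j(\alpha_0)\cong H_{j-d+m}(M).
$$
No local system enters, because $M$ is simply connected. In particular, this group is non-zero for $j=d-m$ and for $j=d+m+1$.
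\end{itemize}

The first lemma says that a visible orbit which is sufficiently separated from all other visible orbits is seen by the comparison form. In this lemma $\alpha_0$ is arbitrary.

\begin{Lemma}
\label{lemma:first}
Let $\alpha_0\leq\alpha\leq\lambda\alpha_0$ with $\lambda>1$. Let $y$ be a closed orbit of $\alpha$ of period $b$. Assume that, for some $c>\lambda b$, the form $\alpha$ has finitely many closed orbits of period less than $c$, and that $y$ is the only visible one. Then, for small $\epsilon>0$, there is a degree-preserving injection
$$
\SH_*(y)\hookrightarrow\SH_*^{(\epsilon,\,b+\epsilon)}(\alpha_0).
$$
\end{Lemma}

\begin{proof}
Set $I=(\epsilon,b+\epsilon)$, where $\lambda\epsilon<b$ and $\lambda(b+\epsilon)<c$. Since $\alpha\geq\alpha_0\geq\alpha/\lambda$, property (SH3) factors the natural map as
$$
\SH^I_*(\alpha)\to\SH^I_*(\alpha_0)\to\SH_*^{\lambda I}(\alpha).
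$$
By (SH1) and (SH2), the composition is an isomorphism and its source is $\SH_*(y)$.
\end{proof}

\begin{Lemma}
\label{lemma:window}
Let $\alpha_0$ be as in Theorem \ref{thm:main}, and let $\alpha_0\leq\alpha\leq\lambda\alpha_0$ with $1<\lambda<1+a_0/T$. For small $\epsilon>0$ and $I=(T-\epsilon,\lambda T+\epsilon)$, the group $\SH^I_j(\alpha)$ is non-zero for $j=d-m$ and for $j=d+m+1$.
\end{Lemma}

\begin{proof}
If $s\neq T$ is a period of a closed orbit of $\alpha_0$, then so is $|T-s|$. Hence $T$ is the only period of $\alpha_0$ in $(T-a_0,T+a_0)$. Since
$$
T-a_0<\frac{T^2}{T+a_0}<\frac T\lambda
\qquad\text{and}\qquad
\lambda T<T+a_0,
$$
this interval contains both $I$ and $I/\lambda$ when $\epsilon$ is small. Furthermore, both $I$ and $I/\lambda$ contain $T$. By (SH2) and (SH3), the composition
$$
\SH_*^{I/\lambda}(\alpha_0)=\SH^I_*(\lambda\alpha_0)\to\SH^I_*(\alpha)\to\SH^I_*(\alpha_0)
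$$
is an isomorphism. It remains to apply (SH4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Pick $\lambda\in(1,\rho)$ with $\alpha\leq\lambda\alpha_0$. Note that $\lambda<2$. By Lemma \ref{lemma:window}, $\alpha$ has a closed orbit of period less than $\rho T$.

Suppose that all such orbits are iterates of one simple orbit $x$. Let $a$ be its period and $\Delta$ its mean index. The iterates of period less than $\rho T$ are then isolated and finite in number. By Lemma \ref{lemma:window} and (SH1), with $\epsilon$ small enough, there are positive integers $k_\pm$ such that
\begin{equation}
\label{eq:carriers}
k_\pm a\in[T,\lambda T],\qquad
\SH_{d-m}(x^{k_-})\neq0,\qquad
\SH_{d+m+1}(x^{k_+})\neq0.
\end{equation}

\emph{Case 1: $x$ is visible.} We claim that $a\geq a_0$. Otherwise $a<a_0\leq T$, and hence
$$
\lambda a<c:=\min\{2a,\rho T\}.
$$
The only closed orbit of period less than $c$ is $x$. By Lemma \ref{lemma:first}, $\SH_*^{(\epsilon,\,a+\epsilon)}(\alpha_0)\neq0$ for small $\epsilon$. This is impossible when $a+\epsilon<a_0$, which proves the claim.

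The interval $[T,\lambda T]$ has length less than $a_0\leq a$. Thus it contains at most one multiple of $a$, and $k_+=k_-$. Now \eqref{eq:carriers} contradicts Corollary \ref{cor:local}(ii).

\emph{Case 2: $x$ is not visible.} By Corollary \ref{cor:local}(i) and \eqref{eq:carriers},
$$
k_-\Delta\leq d-1
\qquad\text{and}\qquad
k_+\Delta\geq d+1.
$$
These inequalities are incompatible when $d=0$. Since $d$ is even, we may therefore assume that $|d|\geq2$. By \eqref{eq:carriers}, the ratios $k_+/k_-$ and $k_-/k_+$ are at most $\lambda$.

If $d>0$, then $\Delta>0$ and
$$
d+1\leq k_+\Delta\leq\lambda k_-\Delta\leq\lambda(d-1).
$$
If $d<0$, then $\Delta<0$ and
$$
|d|+1\leq k_-|\Delta|\leq\lambda k_+|\Delta|\leq\lambda(|d|-1).
$$
Since $\lambda<\rho$, either conclusion contradicts \eqref{eq:rho}.
\end{proof}

\section{Closed Reeb orbits on $S^5$}
\label{sec:S5}

In dimension five, the comparison form need not be periodic and the pinching constant can be raised to two. Recall that a contact form on the standard $S^{2n-1}$ is \emph{dynamically convex} if $\mu_-\geq n+1$ for all of its closed orbits.

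\begin{Theorem}
\label{thm:S5}
Let $\alpha_0$ be a dynamically convex contact form on the standard $S^{2n-1}$, and let $\alpha_0\leq\alpha<2\alpha_0$.
\begin{itemize}
\item[(i)] If $n=3$, the Reeb flow of $\alpha$ has at least two simple closed orbits.
\item[(ii)] For every $n\geq2$, if this flow has only one simple closed orbit, then that orbit is not visible. In particular, its return map has zero fixed point index.
\end{itemize}
\end{Theorem}

The proof uses the local equivariant symplectic homology $\CH_*(y)$ of an isolated orbit $y$, and the following known results.
\begin{itemize}
\item[(CH1)] We have $\SH_j(y)\cong\CH_j(y)\oplus\CH_{j-1}(y)$, and $\CH_*(y)$ is supported in $[\Delta(y)-m,\Delta(y)+m]$; see \cite{GG2}.

\item[(CH2)] Assume that all closed orbits of a Reeb flow on the standard $S^{2n-1}$ are isolated. Then there are closed orbits $y_1,y_2,\dots$ of strictly increasing period with $\CH_{n-1+2i}(y_i)\neq0$; see \cite{GG2}.

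\item[(CH3)] Let $x$ be a simple orbit with return map $F$, all of whose iterates are isolated. If no eigenvalue of $DF$ other than $1$ is a $k$th root of unity, then $\HF_*(F^k)\cong\HF_*(F)$ up to a shift of degree; see \cite{GG1}.

\item[(CH4)] For such an $x$, the Euler characteristic of $\CH_*(x^k)$ is $(-1)^mI_k(F)$, where $I_k$ is the iterated index of \cite{GGo}. Assume that the eigenvalues of $DF$ are $1$ and primitive $q$th roots of unity. Then $I_k(F)=I_q(F)$ whenever $q\,|\,k$, by the subordination theorem of \cite{GGo}.

\item[(CH5)] Assume that $x$ is the only simple closed orbit of a Reeb flow on the standard sphere. Then the mean of the sequence $I_k(F)$ is $\Delta(x)/2>0$. This is the mean Euler characteristic formula; see \cite{GGo} and also \cite{HM,LLW}.

\item[(CH6)] A Reeb flow on the standard sphere has infinitely many simple closed orbits if it has an isolated simple orbit $x$ which is a \emph{symplectically degenerate maximum}. This means that $\Delta(x)\in\Z$ and $\HF_{\Delta(x)+m}(F)\neq0$; see \cite{GHHM}.
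\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:S5}]
Suppose that $x$ is the only simple closed orbit of $\alpha$, and that either $x$ is visible or $n=3$. We derive a contradiction in two steps. The last sentence of (ii) then follows from Lemma \ref{lemma:cover}, since the fixed point index is, up to sign, the Euler characteristic of $\HF_*(F)$.

\emph{Step 1. There is an integer $q$ such that $x^q$ is visible and every visible orbit is an iterate of $x^q$.}

If $x$ is visible, take $q=1$. Otherwise $n=3$ and $\HF_*(F)=0$. Then $x$ is degenerate, and $DF\in\operatorname{Sp}(4)$ has eigenvalues $1,1,\zeta,\zeta^{-1}$.

If $\zeta=1$, or if $\zeta$ is not a root of unity, then no iterate of $x$ is visible by (CH3) and Lemma \ref{lemma:cover}. This contradicts (CH2). Hence $\zeta$ is a primitive $q$th root of unity for some $q\geq2$. For the same reason as above, $x^k$ is not visible when $q\nmid k$, and so $I_k(F)=0$ for such $k$.

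By (CH5), $I_k(F)\neq0$ for some $k$, which must be a multiple of $q$. By (CH4), $I_q(F)\neq0$. Thus $x^q$ is visible.

\emph{Step 2. The orbit $x$ is a symplectically degenerate maximum.}

Set $y=x^q$, and let $b$ be its period. Pick $\lambda\in(1,2)$ with $\alpha\leq\lambda\alpha_0$. The only visible orbit of period less than $2b$ is $y$. By Lemma \ref{lemma:first}, $\SH_*(y)$ embeds into $\SH_*^{(\epsilon,\,b+\epsilon)}(\alpha_0)$.

The latter group vanishes in degrees below $n+1$. Indeed, it can be computed using a small non-degenerate perturbation of $\alpha_0$, and by dynamical convexity all orbits of that perturbation in the window have index at least $n+1$. Hence, by (CH1), there is an integer $j$ with
\begin{equation}
\label{eq:lower}
\CH_j(y)\neq0
\qquad\text{and}\qquad
n+1\leq j\leq\Delta(y)+n-1.
\end{equation}
In particular, $\Delta(y)\geq2$.

The orbits $y_i$ from (CH2) are visible and have strictly increasing periods. Therefore $y_i=y^{k_i}$ with $k_i\geq i$. By (CH1),
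$$
i\,\Delta(y)\leq k_i\Delta(y)\leq n-1+2i+m
$$
for all $i$, and hence $\Delta(y)\leq2$.

We conclude that $\Delta(y)=2$ and that $j=n+1=\Delta(y)+m$ in \eqref{eq:lower}. By (CH1), $\SH_{j+1}(y)\neq0$. Since $\HF_{j+1}(F^q)=0$ by \eqref{eq:index}, Lemma \ref{lemma:cover} gives
$$
\HF_{\Delta(y)+m}(F^q)\neq0.
$$
Theorem \ref{thm:local} now shows that $\HF_*(F)\neq0$, so $x$ is visible. Thus $q=1$, and $x=y$ is a simple symplectically degenerate maximum. By (CH6), the flow has infinitely many simple closed orbits, a contradiction.
\end{proof}

\begin{Corollary}
Let $K\subset\R^6$ be a convex body containing the origin in its interior. Let $W$ be a star-shaped domain with smooth boundary such that
$$
K\subset W\subset\operatorname{int}(\sqrt2\,K).
$$
Then $\partial W$ carries at least two simple closed characteristics.
\end{Corollary}

\begin{proof}
Choose a convex body $K'\subset K$ with smooth, positively curved boundary, so close to $K$ that $W\subset\operatorname{int}(\sqrt2\,K')$. The standard contact form on $\partial K'$ is dynamically convex \cite{HWZ,Lo}. Theorem \ref{thm:S5} applies with this form as $\alpha_0$.
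\end{proof}

\begin{Remark}
The factor two enters through Lemma \ref{lemma:first}: beyond it, the homology of $x^q$ could cancel against that of $x^{2q}$. The assumption $n=3$ is used only in Step 1. In higher dimensions, an invisible orbit can have several resonances, and its first two visible iterates may then have nearly equal periods. We do not know how to exclude this possibility near an arbitrary convex body. Nor do we know whether the number two in Theorem \ref{thm:main} can be replaced by $n$.
\end{Remark}

\end{document}
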